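\documentclass{amsart}
\usepackage{amssymb,euscript,hyperref}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}\newcommand{\bK}{\mathbb K}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\scrA}{\EuScript A}\newcommand{\scrB}{\EuScript B}\newcommand{\scrC}{\EuScript C}
\newcommand{\scrD}{\EuScript D}\newcommand{\scrE}{\EuScript E}\newcommand{\scrF}{\EuScript F}
\newcommand{\scrG}{\EuScript G}\newcommand{\scrH}{\EuScript H}\newcommand{\scrN}{\EuScript N}
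\newcommand{\scrO}{\EuScript O}\newcommand{\scrT}{\EuScript T}
\newcommand{\Hom}{\mathit{Hom}}\newcommand{\Ext}{\mathit{Ext}}\newcommand{\HF}{\mathit{HF}}
\newcommand{\sHom}{\underline{\mathit{Hom}}}\newcommand{\Mut}{\mathit{Mut}}
\newcommand{\iso}{\cong}

\title{Picard-Lefschetz theory and transcendental entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Floer cohomology of iterated Dehn twists can count the solutions of any Diophantine equation. In particular, cubic hypersurfaces of high dimension have monodromy symplectomorphisms whose entropy is the logarithm of a transcendental number.
\end{abstract}

\maketitle

\section{Introduction}
The monodromy of a Lefschetz fibration is recorded by its Fukaya category $\scrA$, where it appears as the Serre functor. In \cite[Theorem 1.1]{seidel20}, the link with the Fukaya category $\scrB$ of the fibre, of real dimension $2n$, takes the form of an exact triangle of bimodules
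\begin{equation}\label{eq:triangle}
\scrA^\vee[-n-1] \stackrel{\delta}{\longrightarrow} \scrA \longrightarrow \scrB.
\end{equation}
Results of this kind reduce the Floer theory of all iterates of the monodromy to finite-dimensional algebra. One may hope that the outcome has a finite description as well, in the manner of Nielsen-Thurston theory. A precise version of that hope is the question raised by Dimitrov, Haiden, Katzarkov and Kontsevich \cite[Section 4.1]{dhkk}: is the entropy of a functor on a smooth and proper category the logarithm of an algebraic number? We answer this in the negative. The counterexamples occur in the monodromy of smooth cubic hypersurfaces, and the same method shows that basic questions about that monodromy are undecidable.

\subsection{Surfaces}
For two non-isotopic essential curves on a surface, the dimension of Floer cohomology is the geometric intersection number. If $\phi$ is pseudo-Anosov, a train track reduces the growth of those numbers to the iteration of an integer matrix. Hence the growth rate is an algebraic integer.

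In higher dimensions, the Picard-Lefschetz formula still supplies an integer matrix, but that only computes Euler characteristics. The actual dimensions depend on which cancellations occur in the exact triangles for Dehn twists. For products of Penner type there are none, and one again gets algebraic numbers \cite{bcjkl}. Our point will be that the cancellations can be made to test polynomial equations.

\subsection{The results}
Consider the affine cubic and its projective closure,
\begin{equation}
M = \{x_0^3 + \cdots + x_n^3 = 1\} \subset \bC^{n+1}, \qquad \bar M \subset \bC P^{n+1}.
\end{equation}
$M$ is the Milnor fibre of the Fermat cubic singularity. By a vanishing cycle, we mean the image of a member of a distinguished basis under the group generated by the Dehn twists along that basis. Floer cohomology is taken with complex coefficients. It is $\bZ$-graded in $M$, and $\bZ/(2n-2)$-graded in $\bar M$. For a product $\phi$ of Dehn twists, the entropy is
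\begin{equation}\label{eq:entropy}
h(\phi) = \sup_{L_0,L_1}\, \limsup_{k \to \infty}\, k^{-1} \log \dim \HF^*(L_0,\phi^k L_1).
\end{equation}
In $M$, the supremum is over all closed exact Lagrangian branes. In $\bar M$, we take it over Lagrangian spheres contained in $M$.

\begin{theorem}\label{th:main}
For all sufficiently large $n$, there are vanishing cycles $W_1,\dots,W_{25}$ such that $\phi = \tau_{W_1} \cdots \tau_{W_{25}}$ has the following properties, both in $M$ and in $\bar M$. For $W = W_{25}$,
\begin{equation}\label{eq:series}
\sum_{k \geq 0} \dim \HF^*(W,\phi^k W)\, z^k = 1 + \frac{1+z}{1+z-C(z)},
\end{equation}
where
\begin{equation}\label{eq:c-theta}
C(z) = \sum_{j \geq 1} (2j-1)\big(4(2j-1)^2 + 6(2j-1) + 8\lfloor \sqrt{j-1} \rfloor + 4\big) z^j.
\end{equation}
The entropy is $h(\phi) = \log \lambda$, where $1/\lambda$ is the unique solution of $C(z) = 1+z$ in $(0,1)$. The number $\lambda = 23.07\ldots$ is transcendental. The function \eqref{eq:series} is meromorphic in the unit disc, with the unit circle as its natural boundary.
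\end{theorem}

\begin{corollary}\label{th:serre}
There is an exact symplectic Lefschetz fibration with $25$ critical points, such that the Serre functor of its Fukaya category has categorical entropy $\log \lambda$, with $\lambda$ transcendental. That category is smooth, proper, and defined over $\bQ$.
\end{corollary}

The square root in \eqref{eq:c-theta} counts integer points on a parabola. Any other equation can be built in as well. For $f \in \bZ[x_1,\dots,x_d]$, write
\begin{equation}
N_j(f) = \#\{\nu \in \bZ^d \,:\, f(\nu) = 0,\ |\nu| < j\}, \qquad |\nu| = \max_i |\nu_i|.
\end{equation}

\begin{theorem}\label{th:diophantine}
Take any nonconstant $f$. For all sufficiently large $n$, there are vanishing cycles $L_0,L_1$, and a product $\phi$ of Dehn twists along vanishing cycles, such that $h(\phi) = 0$ and, in $M$,
\begin{equation}\label{eq:count}
\dim \HF^*(L_0,\phi^k L_1) = 2\big(N_1(f) + \cdots + N_k(f)\big) \quad \text{for all $k \geq 0$.}
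\end{equation}
In $\bar M$, these Floer groups vanish for all $k \geq 0$ if and only if $f$ has no integer zero.
\end{theorem}

\begin{corollary}\label{th:undecidable}
Neither of the following problems is algorithmically solvable, in $M$ or in $\bar M$. In both, the input consists of $n$ together with words in the Dehn twists along a distinguished basis.

(i) Given $\phi$ and vanishing cycles $L_0,L_1$, decide whether $\HF^*(L_0,\phi^k L_1) \neq 0$ for some $k \geq 0$.

(ii) Given $\phi$ and $\phi'$, decide whether $h(\phi) = h(\phi')$.
\end{corollary}

We do not estimate the smallest possible $n$. In Theorem \ref{th:diophantine} it depends on $f$, so Corollary \ref{th:undecidable} is not a statement about a single manifold. The results concern Lagrangian Floer cohomology, and we make no claim about the fixed point version.

\begin{remark}
The closest precedent is the rational map with transcendental dynamical degree found by Bell, Diller and Jonsson \cite{bdj}. There too, the growth rate is a root of a power series whose coefficients are not a linear recurrence. Power series equations for categorical entropy appear in \cite{fan,ouchi}, with rational functions as the series. The idea of encoding Diophantine equations in Hilbert series is due to Anick \cite{anick}. Earlier undecidability results in symplectic topology \cite[Section 6]{seidel07} are based on the word problem for groups. In the positive direction, Kartal \cite{kartal} has shown, under monotonicity and generation assumptions, that $\dim \HF^*(L_0,\phi^k L_1)$ is eventually constant when $\phi$ is symplectically isotopic to the identity.
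\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:algebra} contains the algebra of twists. Sections \ref{sec:posets} and \ref{sec:cubic} show that any category with a full exceptional collection can be realized by vanishing cycles in a cubic, in such a way that the map $\delta$ in \eqref{eq:triangle} vanishes. After that, the problem is one about Serre functors.

Section \ref{sec:renewal} explains how to convert a sequence of polynomial growth into an entropy, while ruling out all unwanted cancellations. Section \ref{sec:diophantine} produces such sequences from Diophantine equations. The pieces are assembled in Section \ref{sec:final}.

\section{Homological algebra\label{sec:algebra}}
This section sets up the terminology, and relates products of twists to Serre functors. The material is of a standard kind, compare \cite[Section 5]{seidel08}.

\subsection{Conventions}
The coefficient field $\bK$ is $\bQ$, $\bC$, or a graded field $\bC[q^{\pm 1}]$ with $q$ of positive even degree. Triangulated categories come with dg or $A_\infty$-enhancements, which functors respect. Their graded morphism spaces $\Hom^*$ are finite-dimensional, and $\dim$ is the total dimension over $\bK$.

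We call a category \emph{directed} if it is generated by an exceptional collection $(E_1,\dots,E_m)$, ordered so that $\Hom^*(E_b,E_a) = 0$ for $a<b$. A directed category has a Serre functor $S$, and any functor $F$ defined on it has adjoints $F^L$ and $F^R$ \cite{bondal-kapranov}. For a fully faithful functor $\iota: \scrC' \to \scrC$ between directed categories, Serre duality gives
\begin{equation}\label{eq:serre-sub}
\iota^R S_{\scrC} \iso S_{\scrC'}\, \iota^L, \quad \text{hence} \quad \iota^R S_{\scrC}\, \iota \iso S_{\scrC'}.
\end{equation}
A bound of the form $\dim \Hom^*(Z',S^k Z) = O(g(k))$ holds for all objects once it holds for a set of split-generators. In particular, such bounds survive extension of the coefficient field.

\subsection{Twists}
For an object $V$, let $T_V Y$ be the cone of the evaluation map $\Hom^*(V,Y) \otimes V \to Y$. If $(E,E')$ is an exceptional pair, $T_E E'$ is again exceptional, and is called a mutation.

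\begin{definition}
A functor $F: \scrC \to \scrD$, with $\scrC$ directed, is \emph{$n$-split} if for each $X$, the unit $X \to F^R F X$ is the inclusion of a direct summand, whose complement is isomorphic to $SX[-n]$.
\end{definition}

For such a functor,
\begin{equation}\label{eq:split-hom}
\begin{aligned}
\Hom^*(FX,FY) &\iso \Hom^*(X,Y) \oplus \Hom^*(X,SY)[-n] \\
&\iso \Hom^*(X,Y) \oplus \Hom^*(Y,X)^\vee[-n].
\end{aligned}
\end{equation}
Hence, $F$ is bijective on $\Hom^*(X,Y)$ whenever $\Hom^*(Y,X) = 0$. In particular, for an exceptional pair,
\begin{equation}\label{eq:mutation}
F(T_E E') \iso T_{FE}(FE').
\end{equation}
By \eqref{eq:serre-sub}, the restriction of an $n$-split functor to a directed full subcategory is again $n$-split.

\begin{lemma}\label{th:twist}
Let $F$ be $n$-split, and set $T = T_{FE_1} \cdots T_{FE_m}$. Then $TY$ is the cone of the counit $FF^R Y \to Y$, for all $Y \in \scrD$. Moreover, $T(FX) \iso F(SX)[1-n]$ for all $X \in \scrC$.
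\end{lemma}

\begin{proof}
Write $Y_a = T_{FE_a} \cdots T_{FE_m} Y$. By descending induction, we construct an object $Q_a \in \langle E_a,\dots,E_m \rangle$ and an exact triangle $FQ_a \to Y \to Y_a$, such that the induced maps
\[
\Hom^*(E_b,Q_a) \longrightarrow \Hom^*(FE_b,Y)
\]
are bijective for $b \geq a$. We start with $Q_{m+1} = 0$.

For the inductive step, put $H = \Hom^*(FE_{a-1},Y_a)$. The octahedral axiom shows that the fibre of $Y \to Y_{a-1}$ is an extension of $H \otimes FE_{a-1}$ by $FQ_a$. Since $F$ is bijective on $\Hom^*(E_{a-1},Q_a)$, that extension is the image of a triangle $Q_a \to Q_{a-1} \to H \otimes E_{a-1}$. This image maps to $FQ_a \to Y \to Y_a$, by the identity on the first term and evaluation on the last. Bijectivity for $b = a-1$ follows from the five lemma. For $b \geq a$, it is inherited from $Q_a$.

At the end we have $Q_1 \iso F^R Y$, which proves the first claim. For $Y = FX$, the counit is left inverse to the image of the unit under $F$. Its cone is therefore $F(SX[-n])[1]$.
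\end{proof}

Applying $T^k$ gives exact triangles
\begin{equation}\label{eq:iterate}
F(S^k F^R Y)[k(1-n)] \longrightarrow T^k Y \longrightarrow T^{k+1} Y.
\end{equation}
As a consequence, for any $Y,Y' \in \scrD$,
\begin{equation}\label{eq:upper}
\dim \Hom^*(Y',T^k Y) \leq \dim \Hom^*(Y',Y) + \sum_{0 \leq l<k} \dim \Hom^*(F^L Y', S^l F^R Y).
\end{equation}

\subsection{One-point extensions}
Take a directed category $\scrC_0$ and an object $X$ of it. There is a directed category $\scrC_0[X] = \langle \scrC_0, E \rangle$ with the following properties: $E$ is exceptional, $\Hom^*(E,\scrC_0) = 0$, and the module $\mathit{hom}(\cdot,E)$ over $\scrC_0$ is represented by $X$. These properties determine it up to equivalence \cite[Section 4]{kuznetsov-lunts}. Every directed category arises from zero by iterating this construction.

If $\iota$ is the inclusion of $\scrC_0$, then $\iota^R E = X$ and $\iota^L E = 0$. Every object $Z$ fits into an exact triangle
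\begin{equation}\label{eq:decompose}
\Hom^*(E,Z) \otimes E \longrightarrow Z \longrightarrow \iota^L Z.
\end{equation}

\section{Posets\label{sec:posets}}
This section shows that every directed category over $\bQ$ can be obtained from a Boolean lattice by mutation. For embeddings into algebraic varieties instead, see \cite{orlov}.

\subsection{Diagrams of spaces}
For a finite poset $P$, let $D(P)$ be the bounded derived category of contravariant functors from $P$ to finite-dimensional $\bQ$-vector spaces. It is directed. The exceptional collection consists of the representable functors $h_p$, listed in any order which extends that of $P$. Let $\Mut(P)$ be the smallest class of objects which contains the $h_p$, and is closed under isomorphism, shift and mutation.

An inclusion $P \subset P'$ of a full subposet induces a fully faithful functor $D(P) \to D(P')$, taking $h_p$ to $h_p$, and hence $\Mut(P)$ into $\Mut(P')$. Its right adjoint is restriction.

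\begin{lemma}\label{th:spaces}
For any $X \in D(P)$, there is a finite simplicial complex $\Delta$ with subcomplexes $\Delta_p$, satisfying $\Delta_{p'} \subset \Delta_p$ for $p \leq p'$, such that the diagram of augmented chain complexes $p \mapsto \tilde C_*(\Delta_p;\bQ)$ is isomorphic to a shift of $X$.
\end{lemma}

\begin{proof}
For $X = 0$, take all spaces to be a point. Any object is obtained from $0$ by repeatedly taking the cone of a morphism from a shifted representable functor. Hence, suppose that $X$ is given by $(\Delta_p)$, and consider the cone of some $g: h_s[e] \to X$. This morphism is a class in $\tilde H_e(\Delta_s;\bQ)$.

Suspending all the spaces has the effect of shifting $X$. By Serre's theorem, rational stable homotopy agrees with rational homology. Therefore, after enough suspensions, a positive multiple of our class is represented by a simplicial map from a triangulated sphere to $\Delta_s$. Attach a triangulated mapping cone of that map to $\Delta$, and include it in $\Delta_p$ exactly when $p \leq s$. The quotient of the new diagram of chain complexes by the old one is a shift of $h_s$, and the connecting morphism is our multiple of $g$. Multiplying $g$ by a nonzero number does not change its cone.
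\end{proof}

\subsection{Embedding directed categories}
The previous lemma allows us to realize one-point extensions inside larger posets.

\begin{lemma}\label{th:extend}
For any $X \in D(P)$, there is a finite poset $P' \supset P$ and an object $E \in \Mut(P')$, such that $\Hom^*(E,D(P)) = 0$ and $E|P \iso X$.
\end{lemma}

\begin{proof}
Take $\Delta$ as in Lemma \ref{th:spaces}. Let $\Sigma$ be the set of its simplices, including the empty one, ordered by reverse inclusion. On $P' = P \sqcup \Sigma$, add the relations $p < \sigma$ for $\sigma \in \Delta_p$. The result is a partial order, with largest element $\emptyset$. Consider the complex
\begin{equation}
E = \Big\{ \cdots \longrightarrow \bigoplus_{\dim \sigma = 1} h_\sigma \longrightarrow \bigoplus_{\dim \sigma = 0} h_\sigma \longrightarrow h_\emptyset \Big\},
\end{equation}
whose differential is the simplicial boundary. Its value at $p \in P$ is the augmented chain complex of $\Delta_p$, so $E|P$ is a shift of $X$. We also have $\Hom^*(E,h_p) = 0$, since no $\sigma$ lies below any $p$.

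The value of $E$ at a nonempty $\sigma$ is the augmented chain complex of that closed simplex, which is acyclic. Hence, $E$ is the projection of $h_\emptyset$ to the right orthogonal of the $h_\sigma$, $\sigma \neq \emptyset$. If $\sigma_1,\dots,\sigma_l$ are the nonempty simplices, listed compatibly with the order, that projection is $T_{h_{\sigma_1}} \cdots T_{h_{\sigma_l}} h_\emptyset$. Each step in this expression is a mutation, so $E \in \Mut(P')$. A shift of $E$ has all the required properties.
\end{proof}

Write $\Lambda_r$ for the poset of subsets of $\{1,\dots,r\}$.

\begin{proposition}\label{th:boolean}
Let $\scrC$ be a directed category over $\bQ$. For some $r$, there is a fully faithful functor $\scrC \to D(\Lambda_r)$ which takes each $E_a$ into $\Mut(\Lambda_r)$.
\end{proposition}

\begin{proof}
Any finite poset is a full subposet of some $\Lambda_r$, by $p \mapsto \{p' \leq p\}$. It is therefore enough to find such a functor into some $D(P)$. Write $\scrC = \scrC_0[X]$, and suppose by induction that $\scrC_0$ has been embedded into $D(P)$. Apply Lemma \ref{th:extend} to the image of $X$. The subcategory of $D(P')$ generated by $\scrC_0$ and $E$ has the properties which characterize $\scrC_0[X]$.
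\end{proof}

\section{Cubic hypersurfaces\label{sec:cubic}}
This section contains all the symplectic geometry that we need. Throughout, $n \geq 4$.

\subsection{Fukaya categories}
Let $\Omega = \bar M \setminus M$ be the hyperplane section at infinity, so that $c_1(\bar M) = (n-1)[\Omega]$. The symplectic structures which $M$ inherits from $\bC^{n+1}$ and from $\bar M$ are Liouville deformation equivalent. We use this to identify a compact piece of the Milnor fibre with a subdomain of $\bar M \setminus \Omega$, after rescaling. We rely on the following known results.

\begin{setup}\label{th:known}
(i) The exact Fukaya category of $M$ is a $\bZ$-graded $A_\infty$-category over $\bC$. One has $\HF^*(L,L) \iso H^*(L)$. For connected $L_0$, the product
\[
\HF^{n-*}(L_1,L_0) \otimes \HF^*(L_0,L_1) \longrightarrow \HF^n(L_0,L_0) \iso \bC
\]
is a perfect pairing \cite[Section 12]{seidel08}. For a framed Lagrangian sphere $V$ and any object $L$, there is an isomorphism $\tau_V L \iso T_V L$ in the derived category \cite[Corollary 17.17]{seidel08}.

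(ii) There is a distinguished basis of vanishing cycles $V_I$, indexed by the subsets $I \subset \{0,\dots,n\}$ and ordered compatibly with inclusion, with the following property. If $I$ precedes $J$, then $\HF^*(V_I,V_J)$ is one-dimensional for $I \subset J$, and zero otherwise. The products of generators, for $I \subset J \subset J'$, are nonzero. For suitable gradings, all these generators have degree $0$. This is the case of exponents $(3,\dots,3)$ in \cite[Theorem 1.1]{futaki-ueda}.

(iii) Counting polygons $u$ in $\bar M$, with weights $q^{u \cdot \Omega}$, gives a $\bZ$-graded $A_\infty$-category over $\bC[q]$, with $|q| = 2n-2$. Its objects are the graded Lagrangian spheres in $M$. Its morphism spaces are free modules of finite rank, and it has no curvature. Setting $q = 0$ recovers the exact Fukaya category on those objects. Setting $q = 1$ recovers the monotone Fukaya category of $\bar M$ \cite[Sections 2 and 3]{sheridan}.
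\end{setup}

We treat two cases simultaneously. In the \emph{affine case}, $\scrF$ is the category from (i), and $\bK = \bC$. In the \emph{projective case}, $\scrF$ is obtained from (iii) by inverting $q$, and $\bK = \bC[q^{\pm 1}]$. In either case, $\dim \Hom^*$ in $\scrF$ is the dimension of the Floer cohomology which appears in the Introduction.

\begin{lemma}\label{th:dehn}
The isomorphism $\tau_V L \iso T_V L$ also holds in the projective case.
\end{lemma}

\begin{proof}
Form the twisted complex $T_V L$ over $\bC[q]$. Modulo $q$, we have a cocycle representing an isomorphism $\tau_V L \to T_V L$. The obstructions to extending it order by order in $q$ lie in
\[
\HF^{1-(2n-2)j}(\tau_V L,\tau_V L) \iso H^{1-(2n-2)j}(S^n) = 0, \quad j \geq 1,
\]
where Floer cohomology is taken in $M$. The extension process terminates for degree reasons. The outcome is an isomorphism modulo $q$. Since all complexes are free and bounded below, it is an isomorphism over $\bC[q]$.
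\end{proof}

\subsection{Splitting the triangle}
We now keep only those $V_I$ with $I \in \Lambda_r$, where $r$ is small compared to $n$. In the terminology of \eqref{eq:triangle}, the next result says that $\delta = 0$. It is related to the appearance of trivial extension algebras in \cite{seidel09}.

\begin{lemma}\label{th:split}
If $n \geq 2r+2$, there is an $n$-split functor $D(\Lambda_r) \otimes \bK \to D^b\scrF$ which takes $h_I$ to $V_I$.
\end{lemma}

\begin{proof}
By Setup \ref{th:known}(i) and (ii), the Floer cohomology groups between our objects in $M$ have a basis
\[
e_{IJ} \in \HF^0(V_I,V_J), \quad e_{IJ}^* \in \HF^n(V_J,V_I), \qquad I \subset J,
\]
where $e_{II}$ is the unit. In the projective case, the $q$-adic spectral sequence degenerates, because $n+1<2n-2$. We therefore get a basis over $\bK$ of the same form, and nonzero products remain nonzero. After rescaling so that $e_{IJ} e_{\emptyset I} = e_{\emptyset J}$, the $e_{IJ}$ span the incidence algebra $\scrA$ of $\Lambda_r$.

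Let $\scrB$ be a strictly unital minimal model for the full subcategory of $\scrF$ on these objects. Consider an operation $\mu^k$, with $k \geq 3$, at most one of whose inputs is some $e^*_{IJ}$. It vanishes if one of the inputs is a unit. Otherwise $k \leq 2r+1$, since strictly increasing chains in $\Lambda_r$ have at most $r$ steps. For degree reasons, a nonzero output requires $k-2$ to be congruent to $0$ or $\pm n$ modulo $2n-2$. The smallest positive number of that form is $n-2 > 2r-1$. Hence, all these operations vanish.

It follows that $\scrA$ is an $A_\infty$-subcategory of $\scrB$ with no higher operations. It also follows that $\scrB = \scrA \oplus \scrN$ as an $A_\infty$-bimodule over $\scrA$, where $\scrN$ is an ordinary bimodule spanned by the $e^*_{IJ}$.

For $I \subset I' \subset J$, the product $e_{II'} e^*_{IJ}$ is nonzero, because its product with $e_{I'J}$ is nonzero by duality. The same applies on the other side. We may therefore normalize each $e^*_{IJ}$ to be the product of $e^*_{\emptyset,\{1,\dots,r\}}$ with elements of the chosen basis of $\scrA$. This determines the bimodule structure, and shows that $\scrN \iso \scrA^\vee[-n]$.

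Let $F$ be the functor induced by $\scrA \subset \scrB$. Then $F^R F X = X \otimes_{\scrA} \scrB$, with the unit coming from the inclusion of $\scrA$. Since $X \otimes_{\scrA} \scrA^\vee = SX$, the functor is $n$-split.
\end{proof}

\begin{proposition}\label{th:realize}
Let $\scrC = \langle E_1,\dots,E_m \rangle$ be a directed category over $\bQ$. For all sufficiently large $n$, there are graded vanishing cycles $W_1,\dots,W_m$, and in both the affine and projective cases an $n$-split functor $F: \scrC \otimes \bK \to D^b\scrF$, such that $FE_a \iso W_a$.
\end{proposition}

\begin{proof}
Compose the functors from Proposition \ref{th:boolean} and Lemma \ref{th:split}. By \eqref{eq:mutation}, Setup \ref{th:known}(i) and Lemma \ref{th:dehn}, each mutation corresponds to replacing a vanishing cycle $W'$ by $\tau_W W'$, where $W$ is another vanishing cycle. Hence, the image of any object of $\Mut(\Lambda_r)$ is represented by a vanishing cycle, which is the same in both cases.
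\end{proof}

In this situation, $\phi = \tau_{W_1} \cdots \tau_{W_m}$ acts on isomorphism classes of Lagrangian submanifolds as the functor $T$ from Lemma \ref{th:twist}. Together with \eqref{eq:split-hom}, this yields
\begin{equation}\label{eq:floer-serre}
\dim \HF^*(W_a,\phi^k W_b) = \dim \Hom^*(E_a,S^k E_b) + \dim \Hom^*(E_a,S^{k+1} E_b).
\end{equation}

\section{Iterating the Serre functor\label{sec:renewal}}
In general, the powers of the Serre functor of a one-point extension are hard to control. This section shows that they can be computed exactly, provided that one first takes the product with a projective line.

\subsection{The statement}
We work over $\bQ$.

\begin{setup}\label{th:renewal-setup}
Let $\Gamma$ be a finite-dimensional algebra whose indecomposable projective modules form an exceptional collection. Write $S_1$ for the Serre functor of $\scrC_1 = D^b(\Gamma)$. We assume that $\dim \Hom^*(\Gamma,S_1^j \Gamma)$ grows at most polynomially in $j$. We are also given an object $x \in \scrC_1$, such that
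\[
a_j = \dim \Hom^*(x,S_1^j x) > 0 \quad \text{for all $j \geq 1$.}
\]
\end{setup}

Let $\scrC_0$ be the bounded derived category of coherent sheaves of $\Gamma$-modules on $\bP^1$. It is directed, with an exceptional collection twice as long as that of $\scrC_1$. Its Serre functor $S_0$ is the product of $S_1$ and of tensoring with $\scrO(-2)[1]$. For $X = x \boxtimes \scrO$, we have
\begin{equation}
c_j = \dim \Hom^*(X,S_0^j X) = (2j-1) a_j, \quad j \geq 1.
\end{equation}
Write $C(z) = \sum_{j \geq 1} c_j z^j$. The series $C(z)-z$ has radius of convergence $1$ and tends to infinity as $z \to 1$. Its coefficients are nonnegative, and positive from $z^2$ on. Hence, $1+z-C(z)$ has a unique zero $1/\lambda$ in $(0,1)$. This zero is simple, and there are no others with $|z| \leq 1/\lambda$.

\begin{proposition}\label{th:renewal}
Let $S$ be the Serre functor of $\scrC = \scrC_0[X] = \langle \scrC_0,E \rangle$. Then
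\begin{equation}\label{eq:renewal}
\sum_{k \geq 0} \dim \Hom^*(E,S^k E)\, z^k = 1 + \frac{z}{1+z-C(z)}.
\end{equation}
The coefficients are asymptotic to a positive multiple of $\lambda^k$. Moreover, $\dim \Hom^*(Z',S^k Z) = O(\lambda^k)$ for all objects $Z,Z'$ of $\scrC$.
\end{proposition}

The analogue of \eqref{eq:renewal} for Euler characteristics is the classical formula for the Coxeter polynomial of a one-point extension, see for instance \cite{happel}. The issue is to show that it holds for total dimensions.

\subsection{Negative objects}
Any $Y,Y' \in \scrC_0$ determine a complex of coherent sheaves $\sHom(Y,Y')$ on $\bP^1$, whose hypercohomology is $\Hom^*(Y,Y')$. The functor $S_0$ preserves these complexes. If $\scrH^i$ are the cohomology sheaves, there is a natural short exact sequence
\begin{equation}\label{eq:hyper}
0 \to H^1(\bP^1,\scrH^{i-1}) \longrightarrow \Hom^i(Y,Y') \longrightarrow H^0(\bP^1,\scrH^i) \to 0.
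\end{equation}
Call $Y$ \emph{negative} if, for each $b \geq 0$, the cohomology sheaves of $\sHom(S_0^{-b} X,Y)$ have no nonzero global sections. For instance, $\Gamma \boxtimes \scrO(-1)$ and $\Gamma \boxtimes \scrO(-2)$ are negative.

\begin{lemma}\label{th:negative}
Let $Y$ be negative, and $U$ a finite-dimensional graded vector space. Take any morphism $g: U \otimes X \to Y$, with cone $Y'$. Then $S_0 Y'$ is negative, and for all $b \geq 1$,
\begin{equation}\label{eq:no-cancel}
\dim \Hom^*(S_0^{-b} X,Y') = \dim \Hom^*(S_0^{-b} X,Y) + c_b \dim U.
\end{equation}
\end{lemma}

\begin{proof}
By negativity for $b = 0$, the morphism $g$ lies in the $H^1$ term of \eqref{eq:hyper}. It therefore vanishes over every affine open subset of $\bP^1$. As a consequence, the map
\[
\sHom(S_0^{-b} X, U \otimes X) \longrightarrow \sHom(S_0^{-b} X,Y)
\]
induced by $g$ is zero on cohomology sheaves.

For $b \geq 1$, the cohomology sheaves of the source are direct sums of copies of $\scrO(-2b)$, and have no sections. Hence, its hypercohomology consists entirely of the $H^1$ term. By naturality of \eqref{eq:hyper}, the map on hypercohomology is zero as well, which proves \eqref{eq:no-cancel}.

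Finally, the cohomology sheaves of $\sHom(S_0^{-b} X,Y')$ are extensions of those of the source by those of the target. For $b \geq 1$, they have no sections. That is the same as saying that $S_0 Y'$ is negative.
\end{proof}

\subsection{The recursion}
For $Z \in \scrC$, write $u(Z) = \dim \Hom^*(E,Z)$. Apply $\iota^R$ to \eqref{eq:decompose}, and use \eqref{eq:serre-sub}. The outcome is an exact triangle in $\scrC_0$,
\begin{equation}\label{eq:step}
\Hom^*(E,Z) \otimes X \longrightarrow \iota^R Z \longrightarrow \iota^L Z \iso S_0^{-1} \iota^R SZ.
\end{equation}

\begin{lemma}\label{th:step}
If $\iota^R Z$ is negative, then so is $\iota^R SZ$, and
\begin{equation}\label{eq:u-step}
u(SZ) = \dim \Hom^*(X,\iota^R SZ) - u(Z).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{th:negative} and \eqref{eq:step}.

For the second one, apply $\Hom^*(\cdot,E)$ to \eqref{eq:decompose}. If the resulting map $\Hom^*(Z,E) \to \Hom^*(E,Z)^\vee$ were nonzero, a shift of $E$ would be a direct summand of $Z$. A shift of $X$ would then be a direct summand of $\iota^R Z$. That contradicts negativity, since $\sHom(X,X) = \Hom^*(x,x) \otimes \scrO$ has sections. Therefore,
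\[
\dim \Hom^*(Z,E) = \dim \Hom^*(\iota^L Z,E) - u(Z).
\]
By Serre duality in $\scrC$, the left hand side is $u(SZ)$. By Serre duality in $\scrC_0$, the space $\Hom^*(\iota^L Z,E) = \Hom^*(\iota^L Z,X)$ is dual to $\Hom^*(X,\iota^R SZ)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:renewal}]
Suppose that $\iota^R Z$ is negative. Write
\[
Y_k = \iota^R S^k Z, \quad u_k = u(S^k Z), \quad y_k(b) = \dim \Hom^*(X,S_0^b Y_k).
\]
All the $Y_k$ are negative. For $b \geq 0$, \eqref{eq:no-cancel} and \eqref{eq:u-step} give
\[
y_{k+1}(b) = y_k(b+1) + c_{b+1} u_k, \qquad u_{k+1} = y_{k+1}(0) - u_k.
\]
Hence $u_{k+1} + u_k = y_0(k+1) + \sum_{l=0}^k c_{k+1-l} u_l$. In terms of generating series,
\begin{equation}\label{eq:generating}
\sum_{k \geq 0} u_k z^k = \frac{u_0 + \sum_{b \geq 1} y_0(b) z^b}{1+z-C(z)}.
\end{equation}
For $Z = SE$, we have $\iota^R Z = S_0 \iota^L E = 0$ and $u_0 = 1$. This proves \eqref{eq:renewal}. The asymptotic statement follows from the properties of the zero $1/\lambda$.

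In general, the numerator in \eqref{eq:generating} converges in the unit disc, so $u_k = O(\lambda^k)$. For any $Y' \in \scrC_0$, repeated use of \eqref{eq:step} gives
\[
\dim \Hom^*(Y',S^k Z) \leq \dim \Hom^*(Y',S_0^k Y_0) + \sum_{l<k} u_l \dim \Hom^*(Y',S_0^{k-l} X).
\]
This is $O(\lambda^k)$, because $S_0$ has polynomial growth. We have now obtained the desired bound when $Z'$ is either $E$ or an object of $\scrC_0$, and $Z$ is one of $SE$, $\Gamma \boxtimes \scrO(-1)$, $\Gamma \boxtimes \scrO(-2)$. Both sets of objects split-generate $\scrC$.
\end{proof}

\section{Diophantine equations\label{sec:diophantine}}
The torus weights in the cohomology of the powers of the canonical bundle of $(\bP^1)^d$ run through the lattice points of a growing cube. This section converts those weights into translations of affine space.

\subsection{A twisted product}
Let $B = (\bP^1)^d$, with the standard action of $G = \mathbb G_m^d$. Write $\chi^\nu$ for the character associated to $\nu \in \bZ^d$. Let $t_\nu$ be the automorphism of $\bP^d$ which extends translation by $\nu$ on $\mathbb A^d$. Consider $G$-equivariant coherent sheaves on $B \times \bP^d$, where $G$ acts trivially on the second factor. The group $\bZ^d$ acts on the category of such sheaves, by
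\[
\Psi_\nu \scrE = \chi^\nu \otimes (\mathrm{id} \times t_\nu)^* \scrE.
\]
Let $\scrT$ be the direct sum of the line bundles $\scrO(\alpha) \boxtimes \scrO(\beta)$, for $\alpha \in \{0,1\}^d$ and $0 \leq \beta \leq d$, with some choice of linearizations. Then $\Psi_\nu \scrT \iso \chi^\nu \otimes \scrT$. By Beilinson's theorem, these objects have no higher $\Ext$ groups among each other, and their summands generate the equivariant derived category. Set
\begin{equation}
\Gamma = \bigoplus_{\nu \in \bZ^d} \Hom_G(\scrT,\Psi_\nu \scrT).
\end{equation}
This is a $\bZ^d$-graded algebra, obtained from the endomorphism algebra of $\scrT$ by a twist in the sense of \cite{zhang}. It is finite-dimensional, and its $2^d(d+1)$ indecomposable projective modules form an exceptional collection.

Tilting identifies the equivariant derived category with the bounded derived category of finite-dimensional $\bZ^d$-graded $\Gamma$-modules, in such a way that $\Psi_\nu$ becomes a shift of grading. Let $\pi$ be the functor to $\scrC_1 = D^b(\Gamma)$ which forgets the grading. Then
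\begin{equation}\label{eq:pi}
\begin{aligned}
\Hom^*(\pi\scrE,\pi\scrE') &\iso \textstyle\bigoplus_\nu \Ext^*_G(\scrE,\Psi_\nu \scrE'), \\
S_1(\pi\scrE) &\iso \pi(\scrE \otimes \omega_{B \times \bP^d})[2d].
\end{aligned}
\end{equation}
The second formula holds because, for graded as well as ungraded modules, the Serre functor is the derived tensor product with $\Gamma^\vee$. In particular, $\dim \Hom^*(\Gamma,S_1^j \Gamma)$ is the same as for the ordinary product $B \times \bP^d$, and has polynomial growth.

For a coherent sheaf $\scrG$ on $\bP^d$, write $\langle \scrG \rangle = \pi(\scrO_B \boxtimes \scrG)$. If $j \geq 1$, the cohomology of $\omega_B^j$ is concentrated in degree $d$. It contains each character with $|\nu|<j$ exactly once, and no others. From \eqref{eq:pi} we get
\begin{equation}\label{eq:cube}
\Hom^*\big(\langle \scrG \rangle, S_1^j \langle \scrG' \rangle\big) \iso \bigoplus_{|\nu|<j} \Ext^*_{\bP^d}\big(\scrG, t_\nu^* \scrG' \otimes \scrO(-(d+1)j)\big)[2dj-d].
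\end{equation}

\subsection{Counting solutions}
Take $f \in \bZ[x_1,\dots,x_d]$ of degree $\kappa \geq 1$. Let $D \subset \bP^d$ be the hypersurface defined by its homogenization, and $o \in \mathbb A^d$ the origin. We use the two objects
\begin{equation}
x' = \langle \scrO_o \rangle, \qquad x'' = \langle \scrO_D \rangle.
\end{equation}
The resolution $\scrO(-\kappa) \to \scrO$ of $\scrO_D$ shows that, for a rational point $p \in \mathbb A^d$, the space $\Ext^*(\scrO_D,\scrO_p)$ vanishes if $f(p) \neq 0$. Otherwise, it has one generator in each of the degrees $0$ and $1$. Combining this with \eqref{eq:cube} yields:

\begin{lemma}\label{th:cross}
For $j \geq 1$, the space $\Hom^*(x'',S_1^j x')$ has dimension $2N_j(f)$, and is concentrated in degrees $d-2dj$ and $d-2dj+1$.
\end{lemma}

Call $f$ \emph{admissible} if $d \geq 2$, and $f(x)$ is coprime to $f(x+\nu)$ for all nonzero $\nu \in \bZ^d$.

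\begin{lemma}\label{th:self}
Suppose that $f$ is admissible, and set $x = x' \oplus x''$. Then, for $j \geq 1$,
\begin{equation}\label{eq:aj}
a_j = \dim \Hom^*(x,S_1^j x) = r_j + 4N_j(f),
\end{equation}
where $r_j > 0$ depends only on $(d,\kappa,j)$. For $d = \kappa = 2$, we have $r_j = 4(2j-1)^2 + 6(2j-1)$.
\end{lemma}

\begin{proof}
We apply \eqref{eq:cube} to the four pairs of summands. By Lemma \ref{th:cross} and Serre duality on $\bP^d$, each of the two mixed pairs contributes $2N_j(f)$. The pair $(x',x')$ contributes $2^d$, coming from $\nu = 0$.

For $(x'',x'')$, write $l = (d+1)j$ and $D_\nu = t_\nu^{-1}(D)$. The $\nu$-th summand is the hypercohomology of
\[
\scrO_{D_\nu}(-l) \longrightarrow \scrO_{D_\nu}(\kappa-l),
\]
where the map is multiplication by the equation of $D$. For $\nu = 0$ this map is zero. For the other $(2j-1)^d-1$ values of $\nu$, it is injective by admissibility. Its cokernel is then $\scrO_{D \cap D_\nu}(\kappa-l)$, where $D \cap D_\nu$ is a complete intersection of type $(\kappa,\kappa)$. The dimensions of the cohomology groups of the twists $\scrO(i)$ on a complete intersection depend only on its numerical type. This proves \eqref{eq:aj}.

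For $d = \kappa = 2$, the $\nu = 0$ term has dimension $(6j-1)+(6j-5)$, and each of the others has dimension $4$. Hence
\[
r_j = 4 + (12j-6) + 4\big((2j-1)^2-1\big),
\]
which is the stated expression.
\end{proof}

\section{The main construction\label{sec:final}}
It remains to combine the results of the previous sections.

\subsection{Entropy}
Let $f$ be admissible. The algebra $\Gamma$ and the object $x$ from Lemma \ref{th:self} satisfy Setup \ref{th:renewal-setup}. We therefore get a directed category $\scrC = \scrC_0[X]$, with an exceptional collection of length $m = 2^{d+1}(d+1)+1$, whose last object is $E$. The associated series is
\begin{equation}\label{eq:cf}
C_f(z) = \sum_{j \geq 1} (2j-1)\big(r_j + 4N_j(f)\big) z^j.
\end{equation}
Let $1/\lambda_f$ be the solution of $C_f(z) = 1+z$ in $(0,1)$. Apply Proposition \ref{th:realize} to $\scrC$, and set $\phi_f = \tau_{W_1} \cdots \tau_{W_m}$. By \eqref{eq:floer-serre} and \eqref{eq:renewal},
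\begin{equation}\label{eq:general-series}
\sum_{k \geq 0} \dim \HF^*(W_m,\phi_f^k W_m)\, z^k = 1 + \frac{1+z}{1+z-C_f(z)}.
\end{equation}
This shows that $h(\phi_f) \geq \log \lambda_f$. The opposite inequality follows from \eqref{eq:upper} and the last part of Proposition \ref{th:renewal}. Hence, in both $M$ and $\bar M$,
\begin{equation}\label{eq:general-entropy}
h(\phi_f) = \log \lambda_f.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $f = x_2 - x_1^2$. This is irreducible and differs from all its nontrivial translates, hence is admissible. We have $m = 25$, and $N_j(f) = 2\lfloor \sqrt{j-1} \rfloor + 1$. Then \eqref{eq:cf} becomes \eqref{eq:c-theta}, and \eqref{eq:general-series} becomes \eqref{eq:series}.

To prove transcendence, let $\theta(z) = \sum_{i \in \bZ} z^{i^2}$. Then $\sum_j N_j(f) z^j = z\theta(z)/(1-z)$. Applying $2z\,d/dz - 1$, we find that
\begin{equation}\label{eq:theta}
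C(z) = R(z) + \frac{4z(1+z)}{(1-z)^2}\, \theta(z) + \frac{8z^2}{1-z}\, \theta'(z),
\end{equation}
where $R(z) = \sum_j (2j-1) r_j z^j$ lies in $\bQ(z)$, and has its only pole at $1$.

We now use a consequence of Nesterenko's theorem \cite{nesterenko}, due to Bertrand \cite{bertrand} and Duverney-Nishioka-Nishioka-Shiokawa \cite{dnns}: if $z$ is algebraic and $0<|z|<1$, the numbers $\theta(z)$, $\theta'(z)$, $\theta''(z)$ are algebraically independent. If $1/\lambda$ were algebraic, the equation $C(1/\lambda) = 1+1/\lambda$ and \eqref{eq:theta} would contradict that. Hence, $\lambda$ is transcendental.

In particular, $C(z)$ is not a rational function. It has integer coefficients and radius of convergence $1$. By the P\'olya-Carlson theorem \cite{carlson}, the unit circle is its natural boundary. The same then holds for \eqref{eq:series}, since each of the two functions is a rational expression in $z$ and the other one.
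\end{proof}

\begin{proof}[Proof of Corollary \ref{th:serre}]
There is an exact Lefschetz fibration with fibre $M$ and vanishing cycles $W_1,\dots,W_{25}$ \cite[Lemma 16.9]{seidel08}. Its Fukaya category, taken to be generated by the Lefschetz thimbles, is the directed category of those vanishing cycles \cite[Section 18]{seidel08}. By \eqref{eq:split-hom}, its derived category is $\scrC \otimes \bC$.

For a smooth and proper category with generator $Z$, the categorical entropy of $S$ is the exponential growth rate of $\dim \Hom^*(Z,S^k Z)$ \cite[Theorem 2.6]{dhkk}. By Proposition \ref{th:renewal}, this is $\log \lambda$.
\end{proof}

\subsection{Orbits of vanishing cycles}
For the next argument, we omit the projective line, and use two separate one-point extensions.

\begin{proof}[Proof of Theorem \ref{th:diophantine}]
Take $\scrC = \scrC_1[x'][x'']$, with new exceptional objects $E'$ and $E''$. These are mutually orthogonal. Apply Proposition \ref{th:realize}, taking $n \geq 2d+2$. Let $L_1$ and $L_0$ be the vanishing cycles representing $FE'$ and $FE''$, respectively. Let $\phi$ be the product of the Dehn twists associated to the exceptional collection of $\scrC_1$ only.

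The restriction $F_1 = F|(\scrC_1 \otimes \bK)$ is $n$-split, and $S_1$ has polynomial growth. Hence, \eqref{eq:upper} shows that $h(\phi) = 0$. From \eqref{eq:serre-sub} and \eqref{eq:split-hom}, we get
\[
\HF^*(L_0,L_1) = 0, \qquad F_1^R L_1 \iso x', \qquad \Hom^*(L_0,F_1 y) \iso \Hom^*(x'',S_1 y)[-n]
\]
for $y \in \scrC_1$, where extension of coefficients to $\bK$ is understood. Then \eqref{eq:iterate} gives exact triangles
\begin{equation}\label{eq:les}
H_k \longrightarrow \HF^*(L_0,\phi^k L_1) \longrightarrow \HF^*(L_0,\phi^{k+1} L_1),
\end{equation}
where $H_k = \Hom^*(x'',S_1^{k+1} x')[k(1-n)-n]$. By Lemma \ref{th:cross}, $\dim H_k = 2N_{k+1}(f)$.

If $f$ has no integer zero, all the $H_k$ vanish, and so do all the Floer groups. Otherwise, the first nonzero $H_k$ gives a nonzero $\HF^*(L_0,\phi^{k+1} L_1)$. This argument applies to both $M$ and $\bar M$.

In $M$, we can also use the $\bZ$-grading. The space $H_k$ is concentrated in degrees $g_k$ and $g_k+1$, where
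\[
g_k = n-d+k(n-1-2d)
\]
is strictly increasing in $k$. By induction, $\HF^*(L_0,\phi^k L_1)$ lies in degrees $\leq g_{k-1}$. Hence, the first map in \eqref{eq:les} is always zero, which proves \eqref{eq:count}.
\end{proof}

\subsection{Undecidability}
We first point out that the constructions are effective. The directed $A_\infty$-categories underlying the categories $\scrC$ used above can be computed from $f$, by linear algebra over $\bQ$. Proposition \ref{th:boolean} says that an isomorphic directed $A_\infty$-category is obtained from some $\Lambda_r$ by finitely many mutations and shifts. An isomorphism between minimal directed $A_\infty$-categories consists of finitely many rational numbers, subject to finitely many equations. An exhaustive search will therefore find $r$ and the mutations. These determine an allowed value of $n$, and the required words in Dehn twists.

\begin{proof}[Proof of Corollary \ref{th:undecidable}]
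No algorithm can decide whether a polynomial with integer coefficients has an integer zero \cite{matiyasevich}. Part (i) follows from this and Theorem \ref{th:diophantine}.

For (ii), take a nonconstant $g \in \bZ[x_1,\dots,x_e]$, and set
\[
f(x,y) = g(x)^2 + (y - x_1^2 - \cdots - x_e^2)^2.
\]
Both $f$ and $f+1$ are monic quadratic polynomials in $y$, with no real root at any real point where $g(x) \neq 0$. Hence, they are irreducible over $\bQ$. Inspection of the coefficient of $y$ shows that neither is invariant under a nontrivial translation. Therefore, both are admissible, and they have the same degree.

The polynomial $f+1$ has no integer zero, while $f$ has one exactly if $g$ does. If $g$ has no integer zero, then $C_f = C_{f+1}$. Otherwise, $C_f > C_{f+1}$ on $(0,1)$, and hence $\lambda_f > \lambda_{f+1}$. Choose $n$ large enough for both constructions. By \eqref{eq:general-entropy}, we have $h(\phi_f) = h(\phi_{f+1})$ if and only if $g$ has no integer zero.
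\end{proof}

\end{document}
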